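\documentclass[a4paper,11pt,DIV=14,headsepline,parskip=half-,abstract=true]{scrartcl}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm,cite}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calM}{\mathcal M}
\newcommand{\calR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Isom}{Isom}
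\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\title{Mean Convex Spheres and Exotic Symmetries\\ in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a family of standardly embedded three-spheres in $\RR^4$, parametrised by $\Sph^3$, which cannot be deformed to a family of mean convex spheres. Thus the parametric $h$-principle for mean convex domains fails in dimension four, already for balls. The same family of balls is obstructed in every Riemannian four-manifold with nonnegative scalar curvature. We also show that the space of balls in $\RR^4$ and its subspace of mean convex balls have nontrivial relative homotopy groups in infinitely many degrees. The proofs combine an exotic action of the icosahedral group on the four-ball with congruences for Miyazawa's Real Seiberg--Witten degree.
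\end{abstract}

\section{Introduction}

On a closed orientable three-manifold, the space of metrics with positive scalar curvature is empty or contractible. This was proved by Bamler-Kleiner~\cite{BK19}, after Marques~\cite{Mar12} had shown that the moduli space is path-connected, and it was extended to manifolds with mean convex boundary by Carlotto-Li~\cite{CL24}. In dimension four, gauge theory changes the picture. Ruberman~\cite{Ru01} found four-manifolds for which this space is disconnected. Very recently, Kang-Park-Taniguchi~\cite{KPT26} proved that even for $\Sph^4$ it is disconnected and has nontrivial homotopy groups in infinitely many degrees.

This article deals with the extrinsic counterpart of these questions. For a closed manifold $\Sigma$ and a Riemannian manifold $(M,g)$ of one dimension higher, one compares the moduli spaces
\begin{equation*}
\calM_{H>0}(\Sigma,M)\subset \calM(\Sigma,M):=\Emb(\Sigma,M)/\Diff(\Sigma)
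\end{equation*}
of mean convex and of arbitrary embedded hypersurfaces. Buzano-Haslhofer-Hershkovits~\cite{BHH21,BHH19} showed that $\calM_{H>0}(\Sph^2,\RR^3)$ is path-connected and that the components of $\calM_{H>0}(T^2,\RR^3)$ correspond to knot types. Buzano-Maillot~\cite{BM23} treated spheres and Heegaard tori in three-manifolds with nonnegative Ricci curvature. In all of these results, the only invariant of a mean convex surface is the isotopy class of the domain it encloses. In ambient dimension at least five, Lawson-Michelsohn~\cite{LM84} proved that a compact domain $K$ with connected boundary is isotopic to a mean convex one as soon as $\pi_1(\partial K)\to\pi_1(K)$ is onto.

These theorems suggest a parametric $h$-principle: the space of mean convex balls should have the weak homotopy type of the space of all balls. We show that this is false in dimension four. Let $D^4\subset\RR^4$ be the closed unit ball and, for a Riemannian four-manifold $(M,g)$ without boundary, put
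\begin{equation*}
\calB(M):=\Emb(D^4,M)/\Diff(D^4).
\end{equation*}
All spaces of maps and metrics carry the $C^\infty$ topology. We write $\calB_{H>0}(M)$ and $\calB_{H\ge0}(M)$ for the subspaces defined by the mean curvature of the boundary, with the convention that $D^4$ has $H=3$. Passing to the boundary identifies $\calB(\RR^4)$ with the component of the round sphere in $\calM(\Sph^3,\RR^4)$, and $\calB_{H>0}(\RR^4)$ with the set of mean convex spheres in this component. Our main result is the following.

\begin{theo}\label{theo.main}
Let $(M,g)$ be a Riemannian four-manifold with nonnegative scalar curvature. There is a continuous map $\Sph^3\to\calB(M)$ which is not homotopic to any map with values in $\calB_{H>0}(M)$. In particular, with the round sphere as base point, the homomorphism
\begin{equation*}
\pi_3\big(\calM_{H>0}(\Sph^3,\RR^4)\big)\longrightarrow\pi_3\big(\calM(\Sph^3,\RR^4)\big)
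\end{equation*}
is not surjective.
\end{theo}

Each member of the family is a standard ball and can be shrunk to a small geodesic ball, so the obstruction is visible only in families. The two spaces also differ in lower degree and in arbitrarily high degree.

\begin{theo}\label{theo.infinite}
The pair $(\calB(\RR^4),\calB_{H>0}(\RR^4))$ is not $2$-connected. For every $n\ge2$ there is $j$ with $n\le j\le 2n+2$ such that $\pi_j(\calB(\RR^4),\calB_{H>0}(\RR^4))$, based at the round ball, is nontrivial.
\end{theo}

\begin{rem}\label{rem.weak}
For Heegaard tori in positively curved lens spaces, replacing $H>0$ by $H\ge0$ removes the obstruction to isotopy~\cite{BM23}. Here it does not. Theorem~\ref{theo.infinite} remains true for $\calB_{H\geq0}$, and so does Theorem~\ref{theo.main} if $M$ is Euclidean space or has positive scalar curvature.
\end{rem}

The same method shows that the theorem of Carlotto-Li has no analogue on the four-ball. Here and below, simple connectivity includes path-connectedness.

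\begin{theo}\label{theo.intrinsic}
The space of metrics on $D^4$ with positive scalar curvature and mean convex boundary is not simply connected, and it has nontrivial homotopy groups in infinitely many degrees. The same holds with positive Ricci or sectional curvature in place of positive scalar curvature.
\end{theo}

\begin{rem}
We do not decide whether $\calM_{H>0}(\Sph^3,\RR^4)$ is itself connected or contractible. Watanabe's disproof of the four-dimensional Smale conjecture~\cite{Wa18} shows that $\calB(\RR^4)$ is not contractible, but it does not say whether its nontrivial families can be made mean convex. For Watanabe's own families we leave this open.
\end{rem}

Let us describe the proofs and what they owe to earlier work. The exotic input is an involution of $\Sph^4$ whose Real Seiberg--Witten degree is $3$. The degree and the example are due to Miyazawa~\cite{Mi23}. That his homotopy sphere is the standard one is proved in the recent preprint~\cite{Std26}, on which we rely. The closest earlier result is that of Kang-Park-Taniguchi~\cite{KPT26}, who apply Seiberg--Witten theory for families to positive scalar curvature on $\Sph^4$.

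In Section~\ref{sec.double} we turn families of mean convex balls into families of four-spheres with positive scalar curvature, by the doubling construction of Gromov-Lawson~\cite{GL80}. Doubling squares the degree of our examples. Since every odd square is $1$ modulo $8$, congruences modulo $8$ give no information about doubles.

In Section~\ref{sec.monopole} we prove finer congruences, using the equivariant $K$-theoretic degree as in Furuta~\cite{Fu01} and Bryan~\cite{Br98}. The main one concerns actions of the icosahedral group: if the associated bundle over the Poincar\'e sphere has fibrewise positive scalar curvature, then the degree of an involution in the group is $\pm1$ modulo $32$.

In Section~\ref{sec.exotic} we construct an icosahedral action on $D^4$ whose double has degree $81$. The icosahedral group serves two purposes. The Poincar\'e sphere is a quotient of $\SO(3)$, which allows us to embed the resulting bundle of balls in $\RR^4$. It is also a homology sphere, which allows us to replace it by $\Sph^3$. Section~\ref{sec.proofs} completes the proofs.

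\section{Doubling mean convex balls}\label{sec.double}

We let $\SO(3)$ act on the first three coordinates of $\RR^4$ and put $\rho=\mathrm{diag}(-1,-1,1,1)$. Throughout the article, $\Gamma\subset\SO(3)$ is either $\langle\rho\rangle$ or an icosahedral group containing $\rho$.

\begin{defi}
A smooth action $\gamma\mapsto\psi_\gamma$ of $\Gamma$ on $D^4$ is \emph{tame} if $\psi_\gamma=\gamma$ near $\partial D^4$ for all $\gamma$. A metric on $D^4$ is \emph{admissible} if $R\ge0$ and $H\ge0$, and $R$ and $H$ do not both vanish identically. A continuous family of metrics $g_y$, indexed by a $\Gamma$-space $Y$, is \emph{equivariant} if $g_{\gamma y}=(\psi_\gamma)_*g_y$.
\end{defi}

Let $X=D^4\cup_{\Sph^3}D^4\cong\Sph^4$ be the double, with the smooth structure given by the radial collar $(x,t)\mapsto(1-t)x$. A tame action doubles to a smooth action on $X$, again denoted by $\psi$. We write $\calR^+(X)$ for the space of metrics with positive scalar curvature on $X$.

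The next proposition is a version of \cite[Theorem 5.7]{GL80}; see B\"ar-Hanke~\cite{BH23} for doubling in families. We give a proof because we need equivariance.

\begin{prop}[Equivariant doubling]\label{prop.double}
Let $\Gamma$ act tamely on $D^4$ and let $Y$ be a compact $\Gamma$-space. If there is an equivariant family $(g_y)_{y\in Y}$ of admissible metrics on $D^4$, then there is an equivariant family $Y\to\calR^+(X)$.
\end{prop}

\begin{proof}
We first make both inequalities strict. For an admissible metric $g$, the quadratic form
\begin{equation*}
Q(u)=\int_{D^4}\big(6|\nabla u|^2+Ru^2\big)+2\int_{\partial D^4}Hu^2
\end{equation*}
is coercive. Hence, with $\nu$ the outer unit normal, the problem
\begin{equation*}
-6\Delta u+Ru=1\ \text{ in }D^4,\qquad 3\partial_\nu u+Hu=1\ \text{ on }\partial D^4
\end{equation*}
has a unique smooth solution, which depends continuously on $g$. Testing with the negative part of $u$ gives $u\ge0$. A zero of $u$ would be a minimum at which one of the two equations fails, so $u>0$. The metric $u^2g$ has scalar curvature $u^{-3}$ and mean curvature $u^{-2}$. This operation commutes with diffeomorphisms, so we may assume that every $g_y$ has $R>0$ and $H>0$.

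Next we straighten the collars. For $s\in[0,1]$, let $c_{y,s}:\Sph^3\times[0,\eps]\to D^4$ be the inward normal exponential map of $(1-s)g_{\mathrm{Eucl}}+sg_y$. By compactness we can choose $\eps$ so that all these maps are embeddings into the region where the action is linear. Note that $c_{y,0}$ is the radial collar. Multiply the velocity field $\partial_sc_{y,s}$ by a fixed cut-off function of the collar coordinate, equal to $1$ on $[0,\eps/2]$ and to $0$ near $\eps$, and let $\Phi_y$ be the time-one map of the resulting vector field on $D^4$. Then $\Phi_{\gamma y}=\psi_\gamma\Phi_y\psi_\gamma^{-1}$, and $\Phi_y\circ c_{y,0}=c_{y,1}$ for $t\le\eps/2$. After replacing $g_y$ by $\Phi_y^*g_y$, the family is still equivariant, and each of its members has the form $g=dt^2+h_t$ in the radial collar for $t\le\eps/2$.

Finally, for small $\delta>0$ let $\varphi$ be the smooth even function with
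\begin{equation*}
\varphi(t)=|t|\ \text{ for }|t|\ge\delta,\qquad\varphi'(t)=\tanh\Big(\tan\frac{\pi t}{2\delta}\Big)\ \text{ for }|t|<\delta.
\end{equation*}
On $[-\delta,\delta]$ we have $0<\varphi\le\delta$ and $\varphi''\ge\frac{\pi}{2\delta}(1-\varphi'^2)$. Define a smooth metric $\bar g$ on $X$ to be $dt^2+h_{\varphi(t)}$ on $\Sph^3\times[-\delta,\delta]$, and $g$ on the rest of both halves. Let $H_t=-\frac12\tr_{h_t}\partial_th_t$, which is uniformly positive for small $t$. From
\begin{equation*}
R_{dt^2+h_t}=R_{h_t}-\tr\partial_t^2h_t+\tfrac34|\partial_th_t|^2-\tfrac14(\tr\partial_th_t)^2
\end{equation*}
we obtain, with all curvatures on the right evaluated at $\varphi(t)$,
\begin{equation*}
R_{\bar g}=\varphi'^2R_g+(1-\varphi'^2)R_h+2\varphi''H\ \ge\ \varphi'^2R_g+(1-\varphi'^2)\Big(R_h+\frac{\pi H}{\delta}\Big).
\end{equation*}
This is positive for a small $\delta$ independent of $y$. The family $\bar g_y$ is equivariant because the action preserves $t$.
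\end{proof}

\section{The monopole map in families}\label{sec.monopole}

Fix a tame action of $\Gamma$, an orientation of $X$, and a $\Gamma$-invariant metric $g_0$ on $X$. The point $(0,0,0,1)$ is fixed, with isotropy representation $\Gamma\subset\SO(3)\subset\SO(4)$. A lift of $\psi_\gamma$ to the spin structure is determined by its value at this point. The group of all lifts is therefore the preimage $\wt\Gamma$ of $\Gamma$ in $\Sp(1)=\Spin(3)$. We choose a lift $\tilde\rho$ of $\rho$, which has order four, and set
\begin{equation*}
G=\Pin(2)\times\wt\Gamma,\qquad\Pin(2)=\Sph^1\cup j\Sph^1\subset\Sp(1).
\end{equation*}

We recall the monopole map from \cite{Fu01,BF04}; see \cite{Ba19} for group actions and families. For a metric $g$ on $X$ it is
\begin{gather*}
\mu_g=l_g+c_g:\ L^2_4(i\Lambda^1)\oplus L^2_4(S^+)\longrightarrow \big(L^2_3(i\Lambda^0)/i\RR\oplus L^2_3(i\Lambda^+)\big)\oplus L^2_3(S^-),\\
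l_g(a,\phi)=(d^*a,\,d^+a,\,D\phi),\qquad c_g(a,\phi)=(0,\,-q(\phi),\,a\cdot\phi),
\end{gather*}
where $D$ is the Dirac operator and $q$ is the usual quadratic map. The group $\Pin(2)$ acts on spinors by quaternionic scalars and on forms through $\Pin(2)/\Sph^1=\{\pm1\}$. We use the following standard properties.
\begin{enumerate}
\item The map $\mu_g$ is $\Pin(2)$-equivariant and natural in $g$. In particular, $\mu_{g_0}$ is $G$-equivariant.
\item The map $c_g$ is quadratic and compact. The operator $l_g$ is Fredholm of index zero, and it is an isomorphism on forms since $b_1(X)=b_2(X)=0$.
\item The zero sets of $\mu_g$ are uniformly bounded for $g$ in a compact set.
\item If $g\in\calR^+(X)$, then $l_g$ is invertible and $\mu_g^{-1}(0)=\{0\}$.
\end{enumerate}

\begin{defi}[Real degree, see \cite{Mi23}]
The element $I=(j,\tilde\rho)\in G$ acts as an involution. The restriction of $\mu_{g_0}$ to the $I$-fixed subspaces is the Real monopole map. Its \emph{Real degree} $d(X,\psi_\rho)$ is the absolute value of the mapping degree of a finite-dimensional approximation.
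\end{defi}

The same definition applies to any orientation-preserving involution of an oriented four-sphere with two-dimensional fixed set. For the covering involution of the double cover branched along a two-knot $S$, it is Miyazawa's invariant $|\deg(S)|$.

Let $s(m)$ be the number of integers $0<i\le m$ with $i\equiv0,1,2,4 \pmod 8$. Thus $s(2)=2$ and $s(m)\ge\lfloor m/2\rfloor$.

\begin{theo}[Congruences for the Real degree]\label{theo.congruence}
Let $d=d(X,\psi_\rho)$.
\begin{enumerate}
\item\label{cong.ico} Let $\Gamma$ be icosahedral, acting on $\SO(3)$ by left multiplication. If there is an equivariant family $\SO(3)\to\calR^+(X)$, then $d\equiv\pm1\pmod{32}$.
\item\label{cong.inv} Let $\Gamma=\langle\rho\rangle$, acting antipodally on $\Sph^m$, $m\geq1$. If there is an equivariant family $\Sph^m\to\calR^+(X)$, then $d\equiv\pm1\pmod{2^{s(m)+2}}$.
\end{enumerate}
\end{theo}

Point~\ref{cong.ico} is the new gauge-theoretic ingredient. Point~\ref{cong.inv} is close in spirit to the results of \cite{KPT26} on $\calR^+(\Sph^4)$, and we claim no priority for it.

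We prove both points together. In the first case let $U=\HH$, with $\wt\Gamma$ acting by left multiplication. In the second let $U=\RR^{m+1}$, with $\tilde\rho$ acting by $-1$. We let $\Pin(2)$ act trivially on $U$. In both cases the hypothesis gives an equivariant family $g_y\in\calR^+(X)$ indexed by the unit sphere $S(U)$. Let $S^U=D(U)/S(U)$ be the representation sphere, with its two fixed points $0$ and $\infty$.

\begin{lemma}\label{lemma.approx}
There are a $G$-representation $W=W_0\oplus W_1$, a $G$-vector bundle $V=V_0\oplus V_1$ over $S^U$, and a proper $G$-map $f:V\to W$ with the following properties.
\begin{enumerate}
\item $V_0=S^U\times W_0$, and $f|_{V_0}$ is the projection to $W_0$.
\item $V_1$ and $W_1$ are quaternionic of the same rank, $\Pin(2)$ acts on them by scalars, and $\wt\Gamma$ acts $\HH$-linearly.
\item The fibre over $\infty$ is $W$, and there $f$ is the identity.
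\item Over $0$, the map $f$ is a finite-dimensional approximation of $\mu_{g_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any metric $g$, the positive square root of $g_0^{-1}g$ is a natural isometry $(TX,g)\to(TX,g_0)$. It identifies the self-dual forms of the two metrics and, $\HH$-linearly, their spinors. We may therefore regard all monopole maps as maps between two fixed Hilbert spaces. For $x=ty\in D(U)$, with $y\in S(U)$, set
\begin{equation*}
\mu_x=l_x+c_x=\begin{cases}\mu_{(1-2t)g_0+2tg_y}&\text{if }0\le t\le\frac12,\\ l_{g_y}+(2-2t)c_{g_y}&\text{if }\frac12\le t\le1.\end{cases}
\end{equation*}
This family is $G$-equivariant and consists of linear isomorphisms over $S(U)$. If $(l_{g_y}+\kappa c_{g_y})(v)=0$ with $\kappa>0$, then $\mu_{g_y}(\kappa v)=0$, and so $v=0$. Hence the zeros of all the $\mu_x$ lie in an open ball of some fixed radius $\Lambda$.

Let $W=W_0\oplus W_1$ run through an exhaustion of the target by finite-dimensional invariant subspaces, where $W_0$ consists of forms and $W_1$ is a quaternionic space of spinors. Let $p_W$ be the orthogonal projection. For $W$ large, it is transverse to every $l_x$, so the spaces $V_x=l_x^{-1}(W)$ form a $G$-vector bundle over $D(U)$. Its form part is trivialised by $l$. For $W$ large, the map $f_x=p_W\mu_x:V_x\to W$ also has no zero of norm $\Lambda$. Otherwise, since $c$ is compact and $l$ is Fredholm, a sequence of such zeros would subconverge to a zero of some $\mu_x$ of norm $\Lambda$.

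Outside the ball of radius $\Lambda$, redefine $f_x$ to be positively homogeneous of degree one. Then $f$ is proper, and $f=l$ both on the form part and over $S(U)$. Using $l$ to identify all fibres over $S(U)$ with $W$, we obtain the bundle and the map over $S^U$.
\end{proof}

Adding the identity map of $W_0^{\oplus7}\oplus W_1$, we may assume that $W_0$ is a sum of eight copies of one representation and that the quaternionic rank $r$ of $W_1$ is even. Then $W_0$ has a $G$-equivariant spin structure. So do $V_1$ and $W_1$, canonically, because $\Sp(r)\times\Sp(1)\to\SO(4r)$ lifts to $\Spin(4r)$. All real ranks are divisible by eight. By the equivariant Thom isomorphism \cite{At68}, there are thus Thom classes $\lambda_V$ and $\lambda_W$ in compactly supported $KO_G$-theory, and a unique $\alpha\in KO_G(S^U)$ with
\begin{equation}\label{eq.degree}
f^*\lambda_W=\alpha\cdot\lambda_V.
\end{equation}
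The restriction of $\alpha$ to $\infty$ is $1$. We denote its restriction to $0$ by $\alpha_0\in RO(G)$, and we identify virtual representations with their characters.

\begin{lemma}\label{lemma.character}
There is an integer $d'=\pm d$ such that, for $(u,\sigma)\in\Pin(2)\times\wt\Gamma$,
\begin{equation*}
\alpha_0(u,\sigma)=\begin{cases}d'&\text{if $u\in j\Sph^1$ and $\sigma$ has order four},\\1&\text{otherwise}.\end{cases}
\end{equation*}
\end{lemma}

\begin{proof}
Every nontrivial element of $\Gamma$ has prime order and fixes a surface in $X$. By Smith theory its fixed set is a two-sphere, and this sphere has self-intersection zero. By the equivariant index theorem \cite{AS68}, the character of the index of $D$ at a lift of this element is a multiple of the self-intersection, so it vanishes. It also vanishes at $\pm1\in\wt\Gamma$. The fibre of $V_1$ over $0$ is therefore isomorphic to $W_1$ as a quaternionic representation of $\wt\Gamma$. Such an isomorphism respects the Thom classes and turns $f_0$ into a proper $G$-map $W\to W$ which is the identity on $W_0$.

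For $z\in G$, restrict \eqref{eq.degree} to the fixed subspace $W^z$ and evaluate at $z$. By the localisation theorem \cite{Se68}, the restriction of $\lambda_W$ is nonzero there. This gives the usual character formula (cf.~\cite{Br98})
\begin{equation*}
\alpha_0(z)=\deg\big(f_0:W^z\to W^z\big).
\end{equation*}
In particular, $\alpha_0(z)=1$ whenever $W_1^z=0$.

For fixed $\sigma$ we have $W_1^{(u,\sigma)}=0$ for all but finitely many $u\in\Sph^1$. By continuity, $\alpha_0=1$ on $\Sph^1\times\wt\Gamma$. Now let $u\in j\Sph^1$, so that $u^2=-1$. If $\sigma$ does not have order four, then $\sigma^2$ has odd order, so a power of $(u,\sigma)$ equals $(-1,1)$, and again $W_1^{(u,\sigma)}=0$. If $\sigma$ has order four, it is conjugate to $\pm\tilde\rho$. All elements of $j\Sph^1$ are conjugate in $\Pin(2)$, and $(-1,-1)$ acts trivially on $W$. Hence $\alpha_0(u,\sigma)=\alpha_0(I)$, which is $\pm d$ by definition.
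\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.congruence}]
We treat the two groups separately.

\begin{case}
$\Gamma$ is icosahedral.
\end{case}

View $U$ as $\CC^2$, with $\wt\Gamma\subset\mathrm{SU}(2)$. Let $b_U\in\wt K_G(S^U)$ be the Bott class, whose restriction to $0$ is $2-U$. The complexification of $\alpha$ has the form $1+\beta\, b_U$ with $\beta\in R(G)$. Restricting to $0$, we find
\begin{equation}\label{eq.beta}
\alpha_0(u,\sigma)-1=\beta(u,\sigma)\,(2-\tr\sigma).
\end{equation}
This determines $\beta(u,\sigma)$ for $\sigma\neq1$. The remaining values are fixed by the circle symmetry.

\begin{claim}\label{claim.zero}
$\beta(u,1)=0$ for all $u\in\Pin(2)$.
\end{claim}

Restrict the group to $\Pin(2)$, which acts trivially on $S^U=\Sph^4$. Restricting \eqref{eq.degree} to $V_0$ and cancelling the Thom class of $W_0$ gives
\begin{equation}\label{eq.euler}
e(W_1)=\alpha\cdot e(V_1),
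\end{equation}
where $e$ is the Euler class, that is, the difference of the two half-spin bundles. Let $\ch_u$ be the ring homomorphism on $K_{\Pin(2)}(\Sph^4)=R(\Pin(2))\otimes K(\Sph^4)$ which evaluates the first factor at $u$ and applies the Chern character to the second. Let $\omega=\ch(b_U)$, a generator of $H^4(\Sph^4)$, and write $\frac12p_1(V_1)=n\omega$.

We have $u=\cos\theta+J\sin\theta$ for a unit imaginary quaternion $J$. With respect to the complex structure $J$, the bundle $V_1$ has Chern roots $\pm x_1,\dots,\pm x_r$, where $\sum x_k^2=n\omega$, and $u$ acts by $e^{i\theta}$. Put $w=2-2\cos\theta$. Up to a sign which is the same for $V_1$ and $W_1$,
\begin{equation*}
\ch_ue(V_1)=\prod_{k=1}^r(2\cosh x_k-2\cos\theta)=w^r+nw^{r-1}\omega,\qquad\ch_ue(W_1)=w^r.
\end{equation*}
As $\ch_u\alpha=1+\beta(u,1)\omega$, equation \eqref{eq.euler} yields $\beta(u,1)\,w=-n$ for all $u\ne1$. Letting $u\to1$ shows that $n=0$, and Claim~\ref{claim.zero} follows.

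\begin{claim}\label{claim.even}
The trivial representation has even multiplicity in $\beta$.
\end{claim}

The Thom isomorphisms for the spin representations $\RR^8$ and $U\oplus\RR^4$ give
\begin{equation*}
\wt{KO}_G(S^U)\cong\wt{KO}_G(S^{U\oplus\RR^8})\cong\wt{KO}_G(\Sph^4),
\end{equation*}
where $G$ acts trivially on the last sphere. They take $\alpha-1$ to a class whose complexification is $\pm\beta\,b$, with $b$ a generator of $\wt K(\Sph^4)$. Taking the $G$-invariant part commutes with complexification. Since $\wt{KO}(\Sph^4)\to\wt K(\Sph^4)$ has image generated by $2b$, Claim~\ref{claim.even} follows.

The group $\wt\Gamma$ has $120$ elements. Exactly $30$ of them have order four, and these have trace zero. By \eqref{eq.beta}, Lemma~\ref{lemma.character} and Claim~\ref{claim.zero}, the character $\beta$ equals $(d'-1)/2$ when $u\in j\Sph^1$ and $\sigma$ has order four, and it vanishes elsewhere. The multiplicity of the trivial representation in $\beta$ is its average over $G$, namely
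\begin{equation*}
\frac12\cdot\frac{30}{120}\cdot\frac{d'-1}{2}=\frac{d'-1}{16}.
\end{equation*}
By Claim~\ref{claim.even}, we conclude that $d'\equiv1\pmod{32}$.

\begin{case}
$\Gamma=\langle\rho\rangle$.
\end{case}

Let $\chi$ and $L$ be the real sign representations of $\Pin(2)$ and of $\wt\Gamma=\langle\tilde\rho\rangle$. By Lemma~\ref{lemma.character},
\begin{equation*}
\alpha_0-1=a\,(1-\chi)(1-L),\qquad a=\tfrac14(d'-1),
\end{equation*}
and $a$ is an integer, being the multiplicity of the trivial representation. The constant maps from $S(U)$ to $0$ and to $\infty$ are $G$-homotopic in $S^U$, so $\alpha_0-1$ vanishes in $KO_G(S(U))$. The subgroup $\Pin(2)\times\{\pm1\}$ acts trivially on $S(U)=\Sph^m$. Taking invariants under it gives $a(1-L)=0$ in $KO(\RP^m)$, where $L$ is now the tautological line bundle. By Adams \cite[Theorem 7.4]{Ad62}, the class $1-L$ has order $2^{s(m)}$. Hence $2^{s(m)+2}$ divides $d'-1$.
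\end{proof}

\section{Exotic symmetries of the four-ball}\label{sec.exotic}

The following theorem collects the results on the Real degree that we import.

\begin{theo}[see \cite{Mi23,Std26}]\label{theo.input}
Let $S\subset\Sph^4$ be the one-roll spin of the pretzel knot $P(-2,3,7)$.
\begin{enumerate}
\item The invariant $|\deg|$ of two-knots in the oriented four-sphere is preserved by orientation-preserving diffeomorphisms, equals $1$ on the unknot, and is multiplicative under connected sums \cite{Mi23}.
\item $|\deg(S)|=3$ \cite[Section 4]{Mi23}.
\item The double cover of $\Sph^4$ branched along $S$ is diffeomorphic to $\Sph^4$ \cite{Std26}.
\end{enumerate}
\end{theo}

The invariant is defined on the branched cover, so it does not depend on an orientation of the two-knot. We also need its value on the mirror image of $S$, which is again $3$. To see this, recall that $(\Sph^4,S)$ is the union of $\Sph^2\times D^2$ and the mapping torus of a diffeomorphism $\eta$ of a three-ball containing the knotted arc, where $\eta$ is the longitudinal twist along the peripheral torus (see \cite[Section 2]{HKM24}). Reversing the circle shows that the mirror image is built in the same way from $\eta^{-1}$. The knot $P(-2,3,7)$ is strongly invertible, and a strong inversion is an orientation-preserving symmetry which conjugates $\eta$ to $\eta^{-1}$. So $S$ and its mirror image are equivalent as unoriented two-knots.

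The covering involution is linear in a chart around a fixed point. By the disc theorem, it is therefore conjugate to an involution $\tau$ of $\RR^4\cup\{\infty\}$ which agrees with $\rho$ outside a compact subset of $\Int D^4$. If $B\subset\Int D^4$ is a round ball centred on the fixed plane of $\rho$, we can \emph{insert $\tau$ in $B$}, that is, replace $\rho|_B$ by a translated and rescaled copy of $\tau$.

Suppose that an involution of $D^4$ is obtained from $\rho$ by inserting $N$ copies of $\tau$ in disjoint balls, each possibly conjugated by a rotation commuting with $\rho$. Its double is the covering involution for a connected sum of $N$ copies of $S$ and $N$ copies of the mirror image, with some choice of orientations of the knots. By Theorem~\ref{theo.input}, the Real degree of the double is
\begin{equation}\label{eq.nine}
d=9^N.
\end{equation}

\begin{prop}[An icosahedral action]\label{prop.ico}
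The icosahedral group $\Gamma$ has a tame action $\psi$ on $D^4$ which is linear near the origin and satisfies $d(X,\psi_\rho)=81$.
\end{prop}

\begin{proof}
The point $(0,0,\frac12,0)$ has stabiliser $\langle\rho\rangle$ in $\Gamma$. Let $\gamma_1,\dots,\gamma_{30}$ represent the cosets in $\Gamma/\langle\rho\rangle$, and let $B$ be a small ball around this point such that the balls $\gamma_iB$ are disjoint and miss the origin. Let $\tau_B$ be the copy of $\tau$ in $B$. Outside these balls, put $\psi_\gamma=\gamma$. If $\gamma\gamma_i=\gamma_k\rho^\epsilon$ with $\epsilon\in\{0,1\}$, put
\begin{equation*}
\psi_\gamma(\gamma_ix)=\gamma_k\tau_B^\epsilon(x)\qquad\text{for }x\in B.
\end{equation*}
This is an action since $\tau_B^2=\id$, and it is smooth since $\tau_B=\rho$ near $\partial B$.

The centraliser of $\rho$ in $\Gamma$ has order four. Thus $\psi_\rho$ preserves exactly two of the balls, acts on each of them by a rotated copy of $\tau$, and exchanges the other $28$ in pairs. Let $h$ be equal to $\rho\circ\psi_\rho$ on one ball of each pair and to the identity elsewhere. Then $h\psi_\rho h^{-1}=\rho$ on all $28$ balls. So \eqref{eq.nine} applies with $N=2$.
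\end{proof}

For Theorem~\ref{theo.infinite} we need involutions which look linear over spheres of high dimension. Let $\calG$ be the group of diffeomorphisms of $\RR^4$ that are the identity outside $D^4$. Fix two disjoint round balls in $\Int D^4$ centred on the fixed plane of $\rho$. If $a$ and $b$ both lie in $\calG$, or both lie in $\rho\calG$, let $a\natural b$ be given by rescaled copies of $a$ and $b$ on the two balls and by $\id$, respectively $\rho$, elsewhere. Then
\begin{equation*}
(a\natural b)(a'\natural b')=aa'\natural\, bb',\qquad\rho\natural\rho=\rho.
\end{equation*}
By expanding either ball linearly to $D^4$, we see that the maps $a\mapsto a\natural\id$ and $a\mapsto\id\natural a$ are homotopic to the identity of $\calG$. Their images commute. Consequently, $(a,b)\mapsto a\natural b$ is homotopic both to $(a,b)\mapsto ab$ and to $(a,b)\mapsto ba$. In particular, $\pi_0(\calG)$ is abelian.

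Set $\tau_0=\tau$ and $\tau_{k+1}=\tau_k\natural\tau_k$, so that $\tau_k$ contains $2^k$ copies of $\tau$.

\begin{lemma}\label{lemma.sum}
For every $k\ge0$ there is a continuous map $h:\Sph^k\to\calG$ with $h(-v)=\tau_k\,h(v)\,\rho$.
\end{lemma}

\begin{proof}
For $k=0$, take $h(1)=\id$ and $h(-1)=\tau\rho$. Given $h$ on $\Sph^k$, let $v\mapsto\bar v$ be a reflection of $\Sph^k$ and put $h'(v)=h(v)\natural h(\bar v)$. Then $h'(-v)=\tau_{k+1}h'(v)\rho$.

We show that $h'$ is homotopic to a constant map. For $k=0$ this holds because $\pi_0(\calG)$ is abelian. For $k\ge1$, choose $v_0$ with $\bar v_0=v_0$ and write $h(v)=h_0(v)a$, where $a=h(v_0)$. Then $h'(v)=(h_0(v)\natural h_0(\bar v))(a\natural a)$. The first factor is homotopic to $v\mapsto h_0(v)h_0(\bar v)$, which represents $[h_0]-[h_0]=0$ in $\pi_k(\calG)$.

We can therefore extend $h'$ over the upper hemisphere of $\Sph^{k+1}$. The relation $h'(-v)=\tau_{k+1}h'(v)\rho$ then extends it over the lower hemisphere.
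\end{proof}

\section{Proofs of the main results}\label{sec.proofs}

We use the standard fact that $\Emb(D^4,M)\to\calB(M)$ is a principal $\Diff(D^4)$-bundle. Local sections are obtained by writing the boundaries of nearby balls as normal graphs.

\begin{proof}[Proof of Theorem~\ref{theo.main}]
Let $\psi$ be the action from Proposition~\ref{prop.ico}, and let $P=\SO(3)/\Gamma$ be the Poincar\'e homology sphere. We first construct a family of balls parametrised by $P$.

Let $\calE$ be the space of embeddings $e:D^4\to\RR^4$ with $e(0)=0$ and $de_0\in\SO(3)$. The group $\Gamma$ acts on $\calE$ from the right by $e\mapsto e\circ\psi_\gamma$. As $\psi$ is linear near the origin, the map $\calE\to\SO(3)$, $e\mapsto de_0$, is equivariant. It is a trivial fibre bundle, and the homotopy $e_t(x)=e(tx)/t$ shows that its fibres are contractible. Hence the bundle $\calE/\Gamma\to P$ has a section. In other words, there is a continuous family of embeddings $e_A:D^4\to\RR^4$, $A\in\SO(3)$, with
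\begin{equation}\label{eq.equivariant}
e_{A\gamma}=e_A\circ\psi_\gamma\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
Their images define a map $K:P\to\calB(\RR^4)$.

\begin{claim}\label{claim.sphere}
$K$ is homotopic to a composition $P\to\Sph^3\xrightarrow{\,K'\,}\calB(\RR^4)$.
\end{claim}

This is an instance of Quillen's plus construction. We have $\calB(\RR^4)=\Emb^+(D^4,\RR^4)/\Diff^+(D^4)$, where $+$ stands for orientation-preserving maps. The inclusion $\SO(4)\subset\Emb^+(D^4,\RR^4)$ is a homotopy equivalence and factors through $\Diff^+(D^4)$, so $\pi_1(\calB(\RR^4))\cong\pi_0(\Diff^+(D^4))$. Since $\Diff^+(\Sph^3)$ is connected \cite{Ce68}, this group is a quotient of $\pi_0(\calG)$ and is therefore abelian. As $\pi_1(P)$ is perfect, $K$ lifts to the universal cover of $\calB(\RR^4)$. The complement $P_0$ of an open ball in $P$ is acyclic, so by obstruction theory $K|_{P_0}$ is null-homotopic. Thus $K$ factors up to homotopy through $P/P_0\cong\Sph^3$, which proves the claim.

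Use a chart $\RR^4\hookrightarrow M$ to regard $K$ and $K'$ as maps to $\calB(M)$. Suppose that $K'$ is homotopic to a map into $\calB_{H>0}(M)$. By Claim~\ref{claim.sphere}, so is $K$. Homotopic maps pull back isomorphic principal $\Diff(D^4)$-bundles, and such an isomorphism preserves the relation \eqref{eq.equivariant}. We thus obtain a continuous family of embeddings $e'_A:D^4\to M$ which satisfies \eqref{eq.equivariant} and has mean convex images.

The metrics $g_A=(e'_{A^{-1}})^*g$ have $R\ge0$ and $H>0$, and they satisfy $g_{\gamma A}=(\psi_\gamma)_*g_A$. Proposition~\ref{prop.double} gives an equivariant family $\SO(3)\to\calR^+(X)$. By Point~\ref{cong.ico} of Theorem~\ref{theo.congruence}, we have $d(X,\psi_\rho)\equiv\pm1\pmod{32}$. But $d(X,\psi_\rho)=81\equiv17\pmod{32}$, a contradiction.
\end{proof}

The two remaining theorems follow from a single statement.

\begin{prop}\label{prop.general}
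Let $Z$ be a space with a continuous action of $\Diff(D^4)$ and a continuous equivariant map to the space of admissible metrics on $D^4$. Let $z_0\in Z$ be fixed by $\rho$. Then $Z$ is not simply connected, and for every $k\ge1$ there is $i$ with $k\le i\le2k+3$ and $\pi_i(Z,z_0)\ne0$.
\end{prop}

\begin{proof}
Let $k\ge0$, let $h$ be as in Lemma~\ref{lemma.sum}, and define $z:\Sph^k\to Z$ by $z(v)=h(v)z_0$. Then $z(-v)=\tau_kz(v)$. Suppose that $z$ extends to $\Sph^m$, $m\geq 1$, with the same symmetry. We apply Proposition~\ref{prop.double} to the tame action generated by $\tau_k$. Then Point~\ref{cong.inv} of Theorem~\ref{theo.congruence} and \eqref{eq.nine} give
\begin{equation*}
9^{2^k}\equiv\pm1\pmod{2^{s(m)+2}}.
\end{equation*}
Now $9^{2^k}+1\equiv2\pmod4$, and by induction on $k$ the largest power of two dividing $9^{2^k}-1$ is $2^{k+3}$. Therefore
\begin{equation}\label{eq.bound}
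s(m)\le k+1.
\end{equation}

A symmetric map on $\Sph^i$ which is homotopic to a constant extends symmetrically to $\Sph^{i+1}$, one hemisphere at a time. If $Z$ were simply connected, we could thus take $k=0$ and $m=2$, contradicting \eqref{eq.bound}. For $k\ge1$, the image of $z$ lies in a single path component, which is a translate of the component of $z_0$. If $\pi_i(Z,z_0)=0$ for $k\le i\le2k+3$, we could take $m=2k+4$. Then $s(m)\ge k+2$, again contradicting \eqref{eq.bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.infinite}]
Let $\Emb_{H>0}\subset\Emb(D^4,\RR^4)$ be the set of embeddings with mean convex image, and let $Z=\Isom(\RR^4)\backslash\Emb_{H>0}$. The group $\Diff(D^4)$ acts on $Z$ by $\psi\cdot[e]=[e\circ\psi^{-1}]$. The map $[e]\mapsto e^*g_{\mathrm{Eucl}}$ is equivariant and takes admissible values, and the class $z_0$ of the inclusion is fixed by $\rho$. So Proposition~\ref{prop.general} applies to $Z$.

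By polar decomposition, $\Emb(D^4,\RR^4)=\Isom(\RR^4)\times\calE'$, where $\calE'$ consists of the embeddings with $e(0)=0$ and $de_0$ symmetric and positive definite. The space $\calE'$ is contractible, and $\Emb_{H>0}$ corresponds to $\Isom(\RR^4)\times Z$. Hence, for $j\ge1$,
\begin{equation*}
\pi_j\big(\calB(\RR^4),\calB_{H>0}(\RR^4)\big)\cong\pi_j\big(\Emb(D^4,\RR^4),\Emb_{H>0}\big)\cong\pi_j(\calE',Z)\cong\pi_{j-1}(Z,z_0).
\end{equation*}
The theorem follows on taking $k=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo.intrinsic}]
Apply Proposition~\ref{prop.general} to the space of metrics in question, taking for $z_0$ a rotationally symmetric spherical cap smaller than a hemisphere.
\end{proof}

Finally, we justify Remark~\ref{rem.weak}. Mean convexity was used only to ensure that the induced metrics on $D^4$ are admissible. This remains true for balls with $H\ge0$ if $M$ has positive scalar curvature. It also remains true in $\RR^4$, which contains no closed minimal hypersurface.

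\end{document}
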